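\documentclass[10pt,a4paper]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[]{Global uniqueness of negatively curved Einstein fillings\\ of CR manifolds in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25; Secondary 32V05, 32Q20, 53C24, 53C43.}

\begin{document}

\begin{abstract}
We prove that a simply connected ACHE (asymptotically complex hyperbolic Einstein) manifold of negative curvature is the only Einstein filling of its conformal infinity, provided its dimension is large compared with bounds on its curvature. The CR structure need not be integrable. Nothing is assumed about the topology or the sectional curvature of a competing filling. In particular, in all sufficiently high dimensions, every compatible almost CR structure near the standard sphere has exactly one ACHE filling, and the Cheng--Yau metric of a domain near the ball is unique as an Einstein filling. These results follow from a Riemannian theorem: a pinched Einstein Cartan--Hadamard manifold of high dimension is determined by its end among all complete manifolds with the same lower Ricci bound.
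\end{abstract}

\maketitle

\section{Introduction}

An ACHE manifold induces on its boundary at infinity a contact distribution $H$ and a compatible, possibly non-integrable, almost CR structure $J$. Matsumoto \cite{Mat22} proposes to use such manifolds to reconstruct the adjoint tractor bundle and the CR Killing operator of $J$. Behind this and similar holographic constructions lies a basic question: to what extent does the boundary determine the filling?

Biquard \cite{Biq} proved that each $J$ near the standard structure of the sphere has an ACHE filling on the ball, and that it is unique among nearby metrics. This leaves room for fillings that are far away or have a different topology. Rollin \cite{Rol} points out the difficulty of deciding whether the K\"ahler-Einstein metrics of Cheng--Yau \cite{CY} are unique as Einstein metrics, and uniqueness of ACHE fillings is among the problems listed in \cite{Mat18}. We prove a global uniqueness theorem in high dimensions.

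For a covariant tensor $T$, let $\norm{T}$ be the maximum of $\abs{T(U_1,\dots,U_j)}$ over unit vectors. Given $\Lambda\ge1$, we call a Riemannian manifold \emph{$\Lambda$-pinched} if it is complete and simply connected, its sectional curvature is at most $-1/\Lambda$, and its curvature tensor satisfies $\norm{\nabla^jR}\le\Lambda$ for $0\le j\le3$. The real, complex and quaternionic hyperbolic spaces are $20$-pinched in every dimension.

\begin{thm}\label{thm:ACHE}
For each $\Lambda\ge1$ there is an integer $N(\Lambda)$ with the following property. Let $(Y,h)$ be a $\Lambda$-pinched ACHE manifold of real dimension at least $N(\Lambda)$, with conformal infinity $(M,H,J)$. Let $(X,g)$ be any connected ACHE manifold having $(M,H,J)$ as a component of its conformal infinity. Then there is an isometry $X\to Y$ that induces the identity on $M$.
\end{thm}

\begin{cor}\label{cor:sphere}
There is an integer $m_0$ such that the following hold for all $m\ge m_0$.
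\begin{enumerate}[(i)]
\item Every compatible almost CR structure on $S^{2m-1}$ that is sufficiently $C^{2,\alpha}$-close to the standard one is the conformal infinity of exactly one connected ACHE manifold, up to isometry. It is not a component of a disconnected conformal infinity of any connected ACHE manifold.
\item If $\Omega\subset\mathbb{C}^m$ is a sufficiently small smooth perturbation of the ball, then every connected ACHE manifold with conformal infinity $\partial\Omega$ is isometric to $\Omega$ with its Cheng--Yau metric. In particular, it is K\"ahler.
\end{enumerate}
\end{cor}

The CR structure enters the proof only through the rate at which two fillings approach each other. The underlying result is Riemannian, and it needs only a lower Ricci bound on the competitor. Let $r$ denote the distance from a fixed point $o\in Y$.

\begin{thm}\label{thm:main}
For each $\Lambda\ge1$ there is an integer $N(\Lambda)$ with the following property. Let $(Y,h)$ be a $\Lambda$-pinched manifold of dimension $N\ge N(\Lambda)$ with $\Ric(h)=-\lambda h$. Let $(X,g)$ be a complete connected Riemannian $N$-manifold with
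\[
E:=\Ric(g)+\lambda g\ge0.
\]
Suppose that $\Phi$ is a $C^3$ diffeomorphism from a closed domain $\mathcal{E}\subset X$ onto $\{r\ge R_0\}\subset Y$, and that $\gamma=\Phi_*g-h$ satisfies
\begin{equation}\label{eq:asymptotic}
\lim_{r\to\infty}(\abs{\gamma}+\abs{\nabla\gamma})=0,\qquad
\int_{r\ge R_0}e^r\bigl(\abs{\gamma}^2+\abs{\nabla\gamma}^2+\abs{\Phi_*E}\bigr)\,dV_h<\infty.
\end{equation}
Then there is an isometry $F\colon X\to Y$ such that $\dist(F,\Phi)\to0$ at infinity.
\end{thm}

The complement of $\mathcal{E}$ need not be compact, so $X$ may have arbitrary further ends. The model $Y$ need not have symmetries or special holonomy, nor be close to a symmetric space. The theorem has content already when $\gamma=0$: neither the metric nor the topology of $Y$ can be changed on a compact set without violating the Ricci bound.

We construct $F$ as a harmonic map into an auxiliary metric $G$ on $Y$, which is defined in Section \ref{sec:auxiliary} after some preparation in Section \ref{sec:prelim}. Section \ref{sec:identities} produces a 1-form on $X$ whose divergence is nonnegative everywhere. Where $dF$ is close to an isometry, this form comes from a Pohozaev-type identity with no linear terms. Where $dF$ is far from an isometry, it comes from the Eells--Sampson formula for $G$. Joining the two causes errors of order at most $N^{3/2}$, and a Hardy-type term of order $N^2$ absorbs them. In Section \ref{sec:rigidity} we show that the total flux is nonpositive, which proves Theorem \ref{thm:main}. Section \ref{sec:ACHE} treats ACHE manifolds.

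Much more is known in the real hyperbolic setting. Rigidity of hyperbolic space was proved with spinors by Min-Oo \cite{MO} and Andersson--Dahl \cite{AD}, and without them by Qing \cite{Qin}, Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. Global uniqueness near the round sphere is due to Chang--Ge--Qing \cite{CGQ} and Chang--Ge--Jin--Qing \cite{CGJQ}. These works rest on positive mass theorems or on volume comparison, whose equality case is constant curvature. For complex hyperbolic space, the rigidity theorems of Herzlich \cite{Her}, Boualem--Herzlich \cite{BH} and Maerten--Minerbe \cite{MM} concern K\"ahler competitors, and Listing \cite{Lis} treats almost Hermitian ones. The closest earlier result is Rollin's theorem \cite{Rol}, proved by Seiberg--Witten theory, that an Einstein metric on the $4$-ball asymptotic to the Bergman metric is isometric to it.

Several ingredients of our proof are borrowed. Bartnik \cite{Bar} applied the Bochner formula to harmonic coordinates to prove rigidity under $\Ric\ge0$. The cancellation of linear terms in our identity is an instance of the linearized Bianchi identity, on which the conservation laws of Abbott--Deser \cite{AbD} also rest. We use the stress-energy tensor of Baird--Eells \cite{BE}, and the pairing with a radial vector field follows vanishing theorems such as Sealey's \cite{Sea}. To our knowledge, the metric $G$, the exact nonlinear form of the identity, and the interpolation between the two formulae are new.

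Our results fall short of a complete answer. The number $N(\Lambda)$ can be extracted from the proof, but it is very large, and we have not computed it. We do not know whether Corollary \ref{cor:sphere} holds for every $m\ge2$, or whether every Cheng--Yau metric is the only Einstein filling of its boundary.

\section{Preliminaries}\label{sec:prelim}

\subsection{Norms and constants}

Until the end of Section \ref{sec:rigidity}, $(Y,h)$ is a $\Lambda$-pinched Einstein manifold of dimension $N\ge4$. Multiplying $g$ and $h$ by $1/\Lambda$ preserves \eqref{eq:asymptotic}. After enlarging $\Lambda$, we may therefore assume that the sectional curvature of $h$ is at most $-1$. Note that $0<\lambda\le\Lambda N$. Unless $G$ is indicated, norms, traces and derivatives on $Y$ refer to $h$, and $\Delta=\tr\nabla^2$.

In Sections \ref{sec:prelim}--\ref{sec:identities}, \emph{the letter $C$ denotes constants that depend only on $\Lambda$}, and $T=O(w)$ means $\norm{T}\le Cw$. We write $\abs{T}$ for the usual tensor norm. For a symmetric 2-tensor $k$, we write $\abs{k}_1$ for the sum of the absolute values of its eigenvalues. The following rules keep track of the dimension.
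\begin{enumerate}[(i)]
\item The norm $\norm{\cdot}$ is submultiplicative for tensor products, and for the contraction of one index of a tensor with one index of another.
\item Contracting two indices of $T$ with a symmetric $k$ gives a tensor of $\norm{\cdot}$-norm at most $\abs{k}_1\norm{T}$. In particular, a trace costs a factor $N$.
\item We have $\abs{k}\le\abs{k}_1\le\sqrt N\abs{k}$ and $\abs{k}\le\sqrt N\norm{k}$.
\end{enumerate}

\subsection{Maps into the model}

Let $(X,g)$ be an $N$-manifold with $E=\Ric(g)+\lambda g\ge0$, and let $F\colon X\to Y$ be smooth. Tensors on $Y$ are evaluated along $F$ without further notation. For an orthonormal frame $\{e_i\}$ of $X$, put
\[
F_i=dF(e_i),\qquad B=\sum_iF_i\otimes F_i,\qquad k=B-I,\qquad S=\nabla dF,\qquad\tau=\sum_iS_{ii}.
\]
Here $h$ identifies symmetric 2-tensors with endomorphisms. The map $F$ is a local isometry exactly when $k=0$. Since $B$ and $F^*h$ have the same eigenvalues, $\abs{F^*h-g}=\abs{k}$. Writing $\sigma=\norm{dF}$, we have
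\begin{equation}\label{eq:dk}
\nabla_jk=\sum_i(S_{ji}\otimes F_i+F_i\otimes S_{ji}),\qquad
\abs{\nabla k}\le2\sigma\abs{S},\qquad\sigma^2\le1+\abs{k}.
\end{equation}

Our sign convention is that $\ip{R(U,V)V,U}$ is the sectional curvature for orthonormal $U,V$. Using an orthonormal frame $\{U_a\}$ of $Y$, define a self-adjoint operator on symmetric 2-tensors by $\mathcal{R}(k)U=k^{ab}R(U,U_a)U_b$. Then $\mathcal{R}(I)=-\lambda I$, and the Ricci identity for $dF$ reads
\begin{equation}\label{eq:Ricci-identity}
\sum_j(\nabla_jS)_{ji}
=\nabla_i\tau+dF(\Ric(g)e_i)-\mathcal{R}(B)F_i
=\nabla_i\tau+dF(Ee_i)-\mathcal{R}(k)F_i.
\end{equation}

\subsection{The distance function}

Set
\[
f=\cosh r,\qquad b=\log f,\qquad\xi=\nabla b=(\tanh r)\,\partial_r,\qquad\mu=\Delta b.
\]
These are smooth on $Y$. Hessian comparison gives $fh\le\nabla^2f\le Cfh$, so
\begin{equation}\label{eq:convexity}
\nabla^2b\ge h-db^2\ge0,\qquad\mu\ge N-1,\qquad\nabla_{\partial_r}\xi=f^{-2}\partial_r.
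\end{equation}
For an endomorphism $A$ and a covariant $j$-tensor $T$, let
$(A\cdot T)(U_1,\dots,U_j)=\sum_iT(\dots,AU_i,\dots)$.

\begin{lem}\label{lem:transport}
Let $T$ be a smooth $j$-tensor on $Y$, let $A$ be a field of symmetric endomorphisms, and let $q$ be a function. Assume that $jA+q\ge a$ for a constant $a>0$. If
\[
\norm{\nabla_\xi T+A\cdot T+qT}\le w
\]
for a smooth function $w>0$ with $\xi w\ge0$, then $\norm{T}\le w/a$.
\end{lem}

\begin{proof}
Maximize $\abs{T(U_1,\dots,U_j)}/w$ over unit vectors based in a closed ball about $o$. We may assume that $t=T(U_1,\dots,U_j)$ is positive at the maximum. Extend the $U_i$ by radial parallel transport. Since $\xi$ points outward and vanishes at $o$, we get $(\nabla_\xi T)(U_1,\dots,U_j)\ge t\,\xi w/w\ge0$. Each $U_i$ maximizes a linear function on the unit sphere, so $T(\dots,AU_i,\dots)=\ip{AU_i,U_i}t$. Hence $at\le w$.
\end{proof}

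\begin{lem}\label{lem:b}
We have $\nabla^jb=O(1)$ for $1\le j\le5$. Consequently $\nabla^j\mu=O(N)$ and $\nabla^j(1/\mu)=O(1/N)$ for $0\le j\le3$.
\end{lem}

\begin{proof}
It suffices to show $\nabla^jf=O(f)$ for $j\le5$, which we know for $j\le2$. Let $3\le j\le5$ and $T=\nabla^jf$. Differentiate $\frac12\abs{df}^2=\frac12(f^2-1)$ a total of $j$ times, and commute derivatives. This expresses
\[
\nabla_{\nabla f}T+(\nabla^2f)\cdot T-fT
\]
as a sum of a bounded number of terms. Each term contains two derivatives of $f$ of order less than $j$, and at most one factor $\nabla^iR$ with $i\le j-2$. The factors are joined by single contractions, and no traces occur. By induction the sum is $O(f^2)$. Divide by $f$ and apply Lemma \ref{lem:transport} with $A=\nabla^2f/f\ge1$, $q=-1$ and $a=j-1$.
\end{proof}

\section{An auxiliary metric on the model}\label{sec:auxiliary}

For a parameter $0<s<1$, put
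\[
W=e^{2sb}=(\cosh r)^{2s}.
\]
Then $\nabla^jW=O(sW)$ for $1\le j\le5$. We want a metric close to $Wh$ for which the identity map is still harmonic. For a metric $G$ on $Y$, let $\Gamma=\nabla^G-\nabla$ be the difference of the Levi-Civita connections.

\begin{prop}\label{prop:G}
If $s$ is sufficiently small in terms of $\Lambda$, there are a complete metric $G$ and a 1-form $\beta$ on $Y$ with the following properties.
\begin{enumerate}[(a)]
\item The identity $(Y,h)\to(Y,G)$ is harmonic, that is, $\Gamma(I)=0$.
\item We have $G\ge\frac12Wh$ and $\abs{G-Wh}\le CsW$. Moreover $\nabla G$ and $\nabla^2G$ are $O(sW)$, $\Gamma=O(s)$, and $\abs{\Gamma}\le C\sqrt N$.
\item The metric $G$ has negative sectional curvature, and its covariant curvature tensor is $O(W)$.
\item We have $\abs{\beta}\le2W$ and $(\nabla^G\beta)(U,U)\ge\frac s2W\abs{U}^2$ for all $U$.
\item The forms $\beta$ and $d\tr G$ vanish at $o$.
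\end{enumerate}
\end{prop}

\begin{proof}
Let $q=\mu+f^{-2}$. We first solve
\begin{equation}\label{eq:kappa}
\xi\kappa+q\kappa=(N-2)sW.
\end{equation}
Multiplying normal coordinates at $o$ by $(\sinh r)/r$ gives a global smooth chart $x$ in which $\xi$ is the Euler field. A smooth positive solution is
\[
\kappa(x)=(N-2)s\int_0^\infty W(e^{-t}x)\exp\Bigl(-\int_0^tq(e^{-t'}x)\,dt'\Bigr)dt.
\]
For $j=0,1,2$ in turn, differentiating \eqref{eq:kappa} shows that $T=\nabla^j\kappa$ satisfies
\[
\nabla_\xi T+(\nabla^2b)\cdot T+qT=O(NsW).
\]
Since $q\ge N-1$ and $\nabla^2b\ge0$, Lemma \ref{lem:transport} gives $\nabla^j\kappa=O(sW)$. Define
\[
G=Wh+\kappa\Bigl(db^2-\frac{\abs{db}^2}{N-2}\,h\Bigr).
\]

(a) We compute
\[
\tr G=NW-\frac{2\kappa\abs{db}^2}{N-2},\qquad
G-\tfrac12(\tr G)h=-\tfrac{N-2}{2}Wh+\kappa\,db^2.
\]
By \eqref{eq:convexity}, the divergence of the last tensor is $(-(N-2)sW+\xi\kappa+q\kappa)\,db=0$. This divergence equals $G(\Gamma(I),\cdot)$, because
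\begin{equation}\label{eq:Gamma}
2G(\Gamma(U,V),U')=(\nabla_UG)(V,U')+(\nabla_VG)(U,U')-(\nabla_{U'}G)(U,V).
\end{equation}

(b) The bounds on $G$ and its derivatives follow from those on $W$, $\kappa$ and $b$. In particular, $G$ is complete for small $s$. The tensor $\nabla G$ is a sum of a bounded number of products of a 1-form and a symmetric 2-tensor, so $\abs{\nabla G}\le C\sqrt N\,W$. The bounds on $\Gamma$ follow from \eqref{eq:Gamma}.

(c) Equation \eqref{eq:Gamma} also gives $\nabla\Gamma=O(s)$. Since
\[
R^G(U,V)=R(U,V)+(\nabla_U\Gamma)_V-(\nabla_V\Gamma)_U+[\Gamma_U,\Gamma_V],
\]
the covariant curvature tensor of $G$ is $W(R+O(s))$. This proves (c) for small $s$.

(d) Write $G(\partial_r,\partial_r)=W\ell^2$. Then
\[
\ell=\Bigl(1+\frac{N-3}{N-2}\,\frac{\kappa\abs{db}^2}{W}\Bigr)^{1/2}
\]
is smooth, with $1\le\ell\le1+Cs$ and $d\ell=O(s)$. Put $\beta=W\ell\,db$. Then $\abs{\beta}\le2W$ and
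\begin{equation}\label{eq:dbeta}
\nabla^G\beta=W(\nabla^2b+O(s)).
\end{equation}
We need the radial component exactly. The field $\partial_r$ is $G$-orthogonal to the spheres about $o$, so $dr(\nabla^G_{\partial_r}\partial_r)=\partial_r\log(\sqrt W\ell)$. Hence
\[
(\nabla^G\beta)(\partial_r,\partial_r)
=\sqrt W\ell\;\partial_r\bigl(\sqrt W\tanh r\bigr)
=W\ell\,(s\tanh^2r+f^{-2})\ge sW.
\]
Let $U=U'+t\partial_r$ with $U'\perp\partial_r$. By \eqref{eq:convexity} and \eqref{eq:dbeta},
\[
(\nabla^G\beta)(U,U)\ge W\bigl((1-Cs)\abs{U'}^2-Cs\abs{t}\abs{U'}+st^2\bigr)\ge\tfrac s2W\abs{U}^2
\]
for small $s$. The inequality extends to $o$ by continuity.

(e) This follows from $db(o)=0$.
\end{proof}

If $F\colon(X,g)\to(Y,G)$ is harmonic, then $\tau+\Gamma(B)=0$. By (a) and (b),
\begin{equation}\label{eq:tau}
\tau=-\Gamma(k),\qquad\abs{\tau}\le C\abs{k}_1.
\end{equation}
Moreover, $\dv F^*\omega=\ip{\nabla^G\omega,B}$ for every 1-form $\omega$ on $Y$. Thus (d) gives
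\begin{equation}\label{eq:div-beta}
\dv F^*\beta\ge\tfrac s2W\tr B.
\end{equation}

\section{Divergence identities}\label{sec:identities}

\subsection{A Pohozaev-type identity}

Let $v$ be a 1-form on $Y$, and let $\delta^*v$ be the symmetric part of $\nabla v$. Set
\[
Z=\tfrac12(\dv v)h-\delta^*v,\qquad\eta=\Delta v-\lambda v.
\]
On an Einstein manifold, the Lichnerowicz Laplacian commutes with $\delta^*$ and with the divergence \cite{Lic}. With our signs, it is $\Delta+\lambda$ on 1-forms and $\Delta+2\mathcal{R}+2\lambda$ on symmetric 2-tensors. Together with $2\dv\delta^*v=\Delta v+d\dv v-\lambda v$, this yields
\begin{equation}\label{eq:Z}
\dv Z=-\tfrac12\eta,\qquad
\Delta Z+2\mathcal{R}(Z)=\tfrac12(\dv\eta)h-\delta^*\eta.
\end{equation}
For a smooth map $F\colon X\to Y$, let $T=F^*h-g-\frac12(\tr k)g$. Define a 1-form $P_v$ on $X$ by
\[
P_v(e_j)=\sum_iZ(S_{ji},F_i)-Z(\tau,F_j)-\tfrac12\ip{\nabla_{F_j}Z,k}-\tfrac12\sum_iT_{ji}\,\eta(F_i).
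\]
We abbreviate $\sum_{i,j}Z(S_{ij},S_{ij})$ to $Z(S,S)$.

\begin{prop}\label{prop:Pohozaev}
For every $v$ and every smooth map $F$,
\[
\dv P_v=Z(S,S)+\ip{E,F^*Z}-Q_1-\tfrac12Q_2,
\]
where
\begin{align*}
Q_1&=Z(\tau,\tau)+k^{ab}\tau^c\nabla_aZ_{bc}+\tfrac12\ip{\nabla_\tau Z,k}
+\tfrac12k^{ab}k^{cd}\nabla_a\nabla_bZ_{cd}+\tr(Z\mathcal{R}(k)k),\\
Q_2&=\eta(k\tau)+\ip{\nabla\eta,k^2}+\ip{F^*h-g,\eta(S)}
-\tfrac12(\tr k)\bigl(\ip{\nabla\eta,k}+\eta(\tau)\bigr).
\end{align*}
\end{prop}

\begin{proof}
We sum over repeated indices. By \eqref{eq:Ricci-identity} and \eqref{eq:dk}, the divergences of the first three terms of $P_v$ are, respectively,
\begin{gather*}
Z(S,S)+(\nabla_{F_j}Z)(S_{ji},F_i)+Z(\nabla_i\tau,F_i)+\ip{E,F^*Z}-\tr(Z\mathcal{R}(k)B),\\
-Z(\nabla_j\tau,F_j)-Z(\tau,\tau)-B^{ab}\tau^c\nabla_aZ_{bc},\\
-\tfrac12B^{ab}k^{cd}\nabla_a\nabla_bZ_{cd}-\tfrac12\ip{\nabla_\tau Z,k}-(\nabla_{F_j}Z)(S_{ji},F_i).
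\end{gather*}
Substitute $B=I+k$. The sum is $Z(S,S)+\ip{E,F^*Z}-Q_1+\frac12\mathcal{L}$, where by \eqref{eq:Z}
\[
\mathcal{L}=-2(\dv Z)(\tau)-\ip{\Delta Z+2\mathcal{R}(Z),k}
=\eta(\tau)+\ip{\nabla\eta,k}-\tfrac12(\dv\eta)\tr k.
\]
For the last term of $P_v$, note that $(\dv T)(e_i)=\ip{\tau,F_i}$ and $\nabla F^*\eta=F^*\nabla\eta+\eta(S)$. The divergence of $T_{ji}\,\eta(F_i)$ is therefore
\[
\eta(B\tau)+\ip{\nabla\eta,B^2-B}+\ip{F^*h-g,\eta(S)}
-\tfrac12(\tr k)\bigl(\ip{\nabla\eta,B}+\eta(\tau)\bigr).
\]
This equals $\mathcal{L}+Q_2$, so the linear terms cancel.
\end{proof}

\begin{rem}
On complex hyperbolic space, the suitably normalized Hamiltonians $V$ of Killing fields satisfy $\Delta V=2\lambda V$. For $v=dV$ one then has $\eta=0$ and $Q_2=0$. The leading boundary coefficients of these functions form the kernel of the CR Killing operator \cite{Mat22} of the sphere. A general filling has no Killing fields, and the term involving $T$ allows us to do without them.
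\end{rem}

From now on we take
\[
v=\frac{2W}{\mu}\,db.
\]
By Lemma \ref{lem:b}, $\nabla^jv=O(W/N)$ for $j\le3$. Since $Z=Wh+\xi(W/\mu)h-\delta^*v$, we obtain
\begin{equation}\label{eq:Z-bounds}
Z=Wh+O(W/N),\qquad\nabla Z,\ \nabla^2Z,\ \eta,\ \nabla\eta=O(W).
\end{equation}

For the rest of this section, $F$ is harmonic into $(Y,G)$. By \eqref{eq:tau} and \eqref{eq:Z-bounds},
\[
\abs{Q_1}+\abs{Q_2}\le CW\bigl(\abs{k}_1^2+\abs{k}\abs{S}\bigr).
\]
For large $N$ we have $Z\ge\frac34Wh$, and in particular $\ip{E,F^*Z}\ge0$. Therefore
\begin{equation}\label{eq:near}
\dv P_v\ge\tfrac12W\abs{S}^2-CNW\abs{k}^2.
\end{equation}

\subsection{The Eells--Sampson formula}

The error in \eqref{eq:near} is quartic in $dF$, and we have no useful a priori bound on $dF$ in the interior of $X$. Where $k$ is large, we use instead
\[
P=\tfrac12d\ip{G,k}=\tfrac12d\bigl(\abs{dF}_G^2-(\tr G)\circ F\bigr).
\]

\begin{lem}\label{lem:far}
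Everywhere on $X$ we have
\begin{equation}\label{eq:far}
\dv P\ge-CNW\tr B.
\end{equation}
For any $L\ge1$, on $\{\abs{k}\le L\}$ we have
\begin{equation}\label{eq:middle}
\dv P\ge\tfrac14W\abs{S}^2-CL^2N^{3/2}W.
\end{equation}
On $\{\abs{k}\le1\}$ we have
\begin{equation}\label{eq:difference}
\abs{P_v-P}\le C(s+N^{-1/2})W\abs{S}+C\sqrt N\,W.
\end{equation}
\end{lem}

\begin{proof}
Let $S^G_{ij}=S_{ij}+\Gamma(F_i,F_j)$. The formula of Eells--Sampson \cite{ES} gives
\begin{equation}\label{eq:ES}
\dv P=\abs{S^G}_G^2+\ip{E,F^*G}+\mathcal{Q}(B),
\end{equation}
where
\[
\mathcal{Q}(B)=\mathcal{K}(B,B)-\ip{\lambda G+\tfrac12\nabla^Gd\tr G,\,B}
\]
and $\mathcal{K}$ is the symmetric bilinear form with
\[
\mathcal{K}(B,B)=-\sum_{i,j}G(R^G(F_i,F_j)F_j,F_i).
\]
By Proposition \ref{prop:G}, $\mathcal{K}(B,B)\ge0$ and $\lambda G+\frac12\nabla^Gd\tr G=O(NW)$. This proves \eqref{eq:far}.

Next apply \eqref{eq:ES} to the identity map of $Y$, which is harmonic and has $P=0$. This gives $\abs{\mathcal{Q}(I)}\le CW\abs{\Gamma}^2\le CNW$. Also $\abs{\mathcal{K}(k,k')}\le CW\abs{k}_1\abs{k'}_1$ for symmetric $k,k'$. On $\{\abs{k}\le L\}$ it follows that
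\[
\abs{\mathcal{Q}(I+k)}\le CW\bigl(N+N\abs{k}_1+\abs{k}_1^2\bigr)\le CL^2N^{3/2}W.
\]
On the same set,
\[
\abs{S^G}_G^2\ge\tfrac14W\abs{S}^2-CW\sigma^4\abs{\Gamma}^2\ge\tfrac14W\abs{S}^2-CL^2NW.
\]
These two estimates prove \eqref{eq:middle}.

Finally, \eqref{eq:dk} gives
\[
(P_v-P)(e_j)=\sum_i(Z-G)(S_{ji},F_i)-Z(\tau,F_j)
-\tfrac12\ip{\nabla_{F_j}(Z+G),k}-\tfrac12\sum_iT_{ji}\,\eta(F_i).
\]
As a 1-form, the first term has norm at most $\sigma\abs{Z-G}\abs{S}$. Here $\abs{Z-G}\le C(s+N^{-1/2})W$, by \eqref{eq:Z-bounds} and Proposition \ref{prop:G}(b). When $\abs{k}\le1$, each of the other three terms has norm at most $CW\abs{k}_1\le C\sqrt N\,W$.
\end{proof}

\subsection{A form with nonnegative divergence}

Let $\zeta$ be the continuous function of $\abs{k}$ that equals $1$ for $\abs{k}\le\frac12$, equals $0$ for $\abs{k}\ge1$, and is affine in between. Given $L\ge1$, put
\[
\varepsilon=\frac{s}{2048},\qquad
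\rho=\sqrt{\varepsilon N}\,\log\bigl(1+\min(\abs{k},L)\bigr),\qquad
\rho_\infty=\sqrt{\varepsilon N}\,\log(1+L).
\]
We define a locally Lipschitz 1-form on $X$ and a smooth 1-form on $Y$ by
\begin{equation}\label{eq:Theta}
\Theta=\zeta P_v+(1-\zeta)P+\rho^2F^*\beta,\qquad
\beta_\infty=\rho_\infty^2\beta-\tfrac12d\tr G.
\end{equation}

\begin{prop}\label{prop:positive}
One can choose $s\le\frac12$, $L$ and $N(\Lambda)$, depending only on $\Lambda$, so that the following holds for $N\ge N(\Lambda)$. For every harmonic map $F\colon(X,g)\to(Y,G)$, we have almost everywhere
\[
\dv\Theta\ge0\quad\text{on $X$},\qquad
\dv\Theta\ge W\abs{k}^2\quad\text{on $\{\abs{k}<\tfrac12\}$}.
\]
Moreover, $\dv F^*\beta_\infty\ge0$.
\end{prop}

\begin{proof}
We choose $s$, then $L$, then $N(\Lambda)$. We use without comment that $d\abs{k}=0$ almost everywhere on each level set of $\abs{k}$.

\emph{Choice of $s$.} By \eqref{eq:dk}, $\abs{d\zeta}\le C\abs{S}$. Hence \eqref{eq:difference} gives
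\[
\abs{\ip{d\zeta,P_v-P}}\le C(s+N^{-1/2})W\abs{S}^2+C\sqrt N\,W\abs{S}.
\]
Fix $s\le\frac12$ so small that Proposition \ref{prop:G} applies and that, for large $N$,
\begin{equation}\label{eq:cutoff}
\abs{\ip{d\zeta,P_v-P}}\le\tfrac18W\abs{S}^2+CNW.
\end{equation}

\emph{Choice of $L$.} On $\{\abs{k}\ge L\}$ we have $\zeta=0$ and $\rho=\rho_\infty$. There, \eqref{eq:far} and \eqref{eq:div-beta} give
\[
\dv\Theta\ge\bigl(\tfrac12s\varepsilon\log^2(1+L)-C\bigr)NW\tr B.
\]
The same lower bound holds for $\dv F^*\beta_\infty$ on all of $X$. Fix $L$ so that the bracket is positive.

\emph{Choice of $N(\Lambda)$.} Assume $N\ge4L^2$. On $\{\abs{k}<L\}$ we then have $\tr B\ge N-\sqrt N\,L\ge N/2$. By \eqref{eq:dk},
\[
\sigma^2\abs{d\rho}^2\le\frac{4\varepsilon N\sigma^4}{(1+\abs{k})^2}\abs{S}^2\le4\varepsilon N\abs{S}^2.
\]
Using \eqref{eq:div-beta} and $\abs{F^*\beta}\le2\sigma W$, we obtain on this set
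\begin{equation}\label{eq:Hardy}
\begin{split}
\dv(\rho^2F^*\beta)
&\ge\frac s2W\rho^2\tr B-4W\sigma\rho\abs{d\rho}\\
&\ge\frac s4W\rho^2\tr B-\frac{16W\sigma^2\abs{d\rho}^2}{s\tr B}\\
&\ge\frac{s\varepsilon}{8}N^2W\log^2(1+\abs{k})-\frac1{16}W\abs{S}^2.
\end{split}
\end{equation}
On $\{\abs{k}<\frac12\}$ we have $\log(1+\abs{k})\ge\abs{k}/2$. There, \eqref{eq:near} and \eqref{eq:Hardy} give
\[
\dv\Theta\ge\Bigl(\frac{s\varepsilon}{32}N^2-CN\Bigr)W\abs{k}^2.
\]
On $\{\frac12\le\abs{k}<L\}$ we have $\log(1+\abs{k})\ge\frac14$. There, \eqref{eq:near}, \eqref{eq:middle}, \eqref{eq:cutoff} and \eqref{eq:Hardy} give
\[
\dv\Theta\ge\Bigl(\frac14-\frac18-\frac1{16}\Bigr)W\abs{S}^2
+\Bigl(\frac{s\varepsilon}{128}N^2-CL^2N^{3/2}\Bigr)W.
\]
Both required inequalities hold once $N$ is large in terms of $\Lambda$.
\end{proof}

\section{Rigidity at infinity}\label{sec:rigidity}

We now prove Theorem \ref{thm:main}, with $s$, $L$ and $N(\Lambda)$ as in Proposition \ref{prop:positive}. From here on, constants may depend on all the data, including $N$. We identify $\mathcal{E}$ with $\{r\ge R_0\}$ by $\Phi$ and put $X'=X\setminus\mathcal{E}$. Note that $1\le W\le e^r$.

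\subsection{Construction of the harmonic map}

We use three standard facts about maps into a complete simply connected manifold of nonpositive curvature, such as $(Y,G)$.
\begin{enumerate}[(i)]
\item On a smooth compact domain, the Dirichlet problem for harmonic maps with $C^3$ boundary values has a solution, which is smooth inside and $C^2$ up to the boundary \cite{Ham,HKW}.
\item If $F$ is harmonic and $F_0$ has tension field $\tau_0$, then $\Delta\dist(F,F_0)\ge-\abs{\tau_0}$ weakly \cite{SY,DW}.
\item Suppose that a harmonic map sends a relatively compact geodesic ball into a ball of the target. Then its differential at the center is bounded in terms of the two radii, the dimension, and a lower Ricci bound of the source \cite{Che}.
\end{enumerate}

By \eqref{eq:asymptotic} and Hessian comparison, we may enlarge $R_0$ so that $\Delta_gr\ge1$ and $\abs{dr}_g\le2$ on $\mathcal{E}$. Let $u$ be a Lipschitz function on $\mathcal{E}$ that vanishes for large $r$. Integrate $u^2\Delta_gr$ by parts. The term on $\partial\mathcal{E}$ is nonpositive, so
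\begin{equation}\label{eq:Poincare}
\int_{\mathcal{E}}u^2\le16\int_{\mathcal{E}}\abs{du}^2.
\end{equation}

Choose a $C^3$ map $F_0\colon X\to Y$ that equals $o$ on $X'\cup\{r\le R_0+1\}$ and equals $\Phi$ on $\{r\ge R_0+2\}$. Exhaust $X$ by smooth compact domains $\Omega_\nu$. Let $F^{(\nu)}\colon\Omega_\nu\to(Y,G)$ be the harmonic map with boundary values $F_0$.

\begin{prop}\label{prop:existence}
A subsequence of $F^{(\nu)}$ converges smoothly on compact sets to a harmonic map $F\colon X\to(Y,G)$. The set $F(X')$ is bounded. On $\mathcal{E}$, both $\dist_h(F,\Phi)$ and $\abs{k}$ tend to $0$ at infinity, and
\begin{equation}\label{eq:integrable}
\int_{\mathcal{E}}W\bigl(\abs{k}^2+\abs{S}^2+\abs{E}\bigr)<\infty.
\end{equation}
\end{prop}

\begin{proof}
Let $\tau_0$ be the tension field of $F_0$ with respect to $G$. It is supported in $\mathcal{E}$. By Proposition \ref{prop:G}(a), $\abs{\tau_0}\le C(\abs{\gamma}+\abs{\nabla\gamma})$ for large $r$. Thus $\abs{\tau_0}_G$ belongs to $L^2$ and is $o(\sqrt W)$ at infinity.

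The function $u_\nu=\dist_G(F^{(\nu)},F_0)$ vanishes on $\partial\Omega_\nu$, and we extend it by zero. By (ii),
\[
\int\abs{du_\nu}^2\le\int_{\mathcal{E}}\abs{\tau_0}_G\,u_\nu.
\]
Together with \eqref{eq:Poincare}, this bounds $u_\nu$ in $L^2(\mathcal{E})$. The local maximum estimate for subsolutions then bounds $u_\nu$ on compact subsets of $\{r\ge R_0+1\}$. On the rest of $\Omega_\nu$ the function $u_\nu$ is subharmonic, so it is bounded by its maximum on $\{r=R_0+1\}$. By (iii) and elliptic regularity, a subsequence converges to a harmonic map $F$, and $F(X')$ is bounded.

The function $u=\dist_G(F,F_0)$ lies in $L^2(\mathcal{E})$. The local maximum estimate on unit balls shows that $u=o(\sqrt W)$. On each unit ball of $(Y,h)$, the metric $G$ is uniformly comparable to $h$ times the value of $W$ at the center. Hence
\[
\dist_h(F,\Phi)\to0,\qquad\int_{\mathcal{E}}W\dist_h(F,\Phi)^2<\infty.
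\]
Applying (iii) on unit balls, with $G$ divided by the value of $W$ at the center, shows that $\abs{dF}$ is bounded on $\mathcal{E}$.

Now use $h$-normal coordinates about a point of $\mathcal{E}$ with $r$ large. On a ball of fixed radius, the coefficients of $g$ and the Christoffel symbols of $h$ and $G$ are uniformly bounded in $C^1$. Subtracting the expressions for the tension fields of $F$ and $\Phi$, we find that $w=F-\Phi$ satisfies
\[
\abs{g^{ij}\partial_i\partial_jw}\le C\bigl(\abs{w}+\abs{\partial w}+\abs{\tau_0}\bigr).
\]
We also have
\[
\abs{k}\le C\bigl(\abs{\gamma}+\abs{w}+\abs{\partial w}\bigr),\qquad
\abs{S}\le C\bigl(\abs{\nabla\gamma}+\abs{w}+\abs{\partial w}+\abs{\partial^2w}\bigr).
\]
The interior $L^p$ estimate for second derivatives, with $p>N$, shows that $w\to0$ in $C^1$. Hence $\abs{k}\to0$. Multiply the estimate for $p=2$ by $W$, and sum over a covering of bounded multiplicity. With \eqref{eq:asymptotic}, this gives \eqref{eq:integrable}.
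\end{proof}

\subsection{The flux through the other ends}

For large $R$, let $\chi_R\colon X\to[0,1]$ be a Lipschitz function with $\abs{d\chi_R}\le1$. We require that $\chi_R=1$ within distance $R$ of $\mathcal{E}$, and that $\chi_R=0$ at distance at least $R+1$ from $\mathcal{E}$. Since $X$ is complete and $\partial\mathcal{E}$ is compact, the support of $\chi_R$ meets $\overline{X'}$ in a compact set. If $\overline{X'}$ is compact, the next lemma is trivial.

\begin{lem}\label{lem:other-ends}
We have $\liminf_{R\to\infty}\int_X\ip{d\chi_R,\Theta}\ge0$.
\end{lem}

\begin{proof}
Let $\omega$ be $\beta$ or $\beta_\infty$. Both forms vanish at $o$, so $(1-\chi_R)F^{(\nu)*}\omega$ vanishes on $\partial\Omega_\nu$. Hence
\[
\int_{\Omega_\nu}\ip{d\chi_R,F^{(\nu)*}\omega}
=\int_{\Omega_\nu}(1-\chi_R)\dv F^{(\nu)*}\omega.
\]
The left side converges as $\nu\to\infty$, and the integrand on the right is nonnegative. For $\omega=\beta_\infty$ we conclude that
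\begin{equation}\label{eq:sign}
\int_X\ip{d\chi_R,F^*\beta_\infty}\ge0.
\end{equation}
For $\omega=\beta$, Fatou's lemma and \eqref{eq:div-beta} show that $dF\in L^2(X')$.

By (iii), $dF$ is bounded on $X'$. The Eells--Sampson formula gives
\[
\tfrac12\Delta\abs{dF}_G^2\ge\abs{S^G}_G^2-\lambda\abs{dF}_G^2.
\]
Integrating against squares of cutoff functions shows that $S^G\in L^2(X')$, and hence $S\in L^2(X')$.

Where $\abs{k}\ge L$, we have $\Theta-F^*\beta_\infty=\frac12d\abs{dF}_G^2$. Where $\abs{k}<L$, this difference is bounded on $X'$ by $C(1+\abs{S})$, and $\abs{dF}^2\ge N/2$. In both cases,
\[
\abs{\Theta-F^*\beta_\infty}\le C\bigl(\abs{dF}\abs{S}+\abs{dF}^2\bigr)\quad\text{on $X'$}.
\]
The right side is integrable. Therefore $\int\ip{d\chi_R,\Theta-F^*\beta_\infty}\to0$, and \eqref{eq:sign} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The form $\Theta$ contains terms linear in $k$ and $S$, so \eqref{eq:integrable} does not directly bound its flux through large spheres in $\mathcal{E}$. We therefore cut off $v$, rather than $P_v$.

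Let $\phi_R=\phi(b-R)$, where $\phi$ is smooth, equals $1$ on $(-\infty,0]$, and vanishes on $[1,\infty)$. Take $R$ so large that $b\circ F<R-1$ on $\overline{X'}$ and on $\{\abs{k}\ge\frac12\}$. This is possible by Proposition \ref{prop:existence}. Define
\[
\Theta_R=
\begin{cases}
\Theta&\text{where $b\circ F\le R$},\\
P_{\phi_Rv}+\phi_R\,\rho^2F^*\beta&\text{where $b\circ F\ge R-1$}.
\end{cases}
\]
The two definitions agree on the overlap. The form $\chi_R\Theta_R$ is Lipschitz and has compact support.

Apply Proposition \ref{prop:Pohozaev} to $\phi_Rv$, whose derivatives up to order three are bounded by $CW$. Use \eqref{eq:tau} and the bounds $\rho\le C\abs{k}$ and $\abs{d\rho}\le C\abs{S}$. On $A_R=\{R\le b\circ F\le R+1\}\subset\mathcal{E}$ we obtain
\[
\abs{\dv\Theta_R}\le CW\bigl(\abs{k}^2+\abs{S}^2+\abs{E}\bigr),
\]
with $C$ independent of $R$. Since $\int_X\dv(\chi_R\Theta_R)=0$, it follows that
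\[
\int_{b\circ F<R}\chi_R\dv\Theta
\le C\int_{A_R}W\bigl(\abs{k}^2+\abs{S}^2+\abs{E}\bigr)-\int_X\ip{d\chi_R,\Theta}.
\]
By \eqref{eq:integrable} and Lemma \ref{lem:other-ends}, the upper limit of the right side as $R\to\infty$ is nonpositive. Proposition \ref{prop:positive} now shows that $\dv\Theta=0$ almost everywhere, and that $k=0$ wherever $\abs{k}<\frac12$.

The set $\{k=0\}=\{\abs{k}<\frac12\}$ is thus open and closed. It is nonempty by Proposition \ref{prop:existence}, so it is all of $X$. Hence $F\colon(X,g)\to(Y,h)$ is a local isometry. Since $X$ is complete and connected and $Y$ is simply connected, $F$ is an isometry. \qed

\section{Uniqueness of ACHE fillings}\label{sec:ACHE}

\subsection{Definitions and known results}

Let $X$ be the interior of a compact $2m$-manifold with boundary $M$, where $m\ge2$. Let $H=\ker\theta$ be a contact distribution on $M$. A smooth complex structure $J$ on $H$ is \emph{compatible} if $d\theta(\cdot,J\cdot)$ is symmetric and positive definite on $H$. Extend this form by zero along the Reeb field. On a collar $[1,\infty)_t\times M$, put
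\[
g_\theta=dt^2+\tfrac12\sinh^2t\;d\theta(\cdot,J\cdot)+\sinh^2t\cosh^2t\;\theta^2.
\]
Fix $\alpha\in(0,1)$, and let $C^{j,\alpha}_\delta=e^{-\delta t}C^{j,\alpha}$ denote the weighted H\"older spaces.

A smooth metric $g$ on $X$ is \emph{ACH with conformal infinity $(M,H,J)$} if $g-g_\theta\in C^{2,\alpha}_\delta$ in some such collar, for some $\delta\in(0,1]$. A change of $\theta$ is compensated by a change of collar. The metric is \emph{ACHE} if moreover $\Ric(g)=-2(m+1)g$.

We use the following results of Biquard \cite[Chapter I]{Biq}; see also \cite{Mat21}. In the first two, $h$ is an ACHE metric of negative sectional curvature.
\begin{enumerate}[(B1)]
\item Let $\delta>0$ be small, and let $\hat g$ be sufficiently close to $h$ in $C^{2,\alpha}_\delta$. Then there is a $C^{3,\alpha}$ diffeomorphism $\Psi$, inducing the identity on the boundary, such that $\gamma=\Psi^*\hat g-h$ lies in $C^{2,\alpha}_\delta$ and satisfies $\dv\gamma=\frac12d\tr\gamma$.
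\item On symmetric 2-tensors, $\Delta+2\mathcal{R}\colon C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ is an isomorphism for $0<\delta<2m$.
\item Each compatible $J$ on $S^{2m-1}$ that is sufficiently $C^{2,\alpha}$-close to the standard structure $J_0$ is the conformal infinity of an ACHE metric $h_J$ on the ball. As $J\to J_0$, the metric $h_J$ converges to the complex hyperbolic metric $h_0$, uniformly in $C^{2,\alpha}$.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm:ACHE}}

Identify the collars of $M$ in $X$ and $Y$, using the same contact form. Near infinity, $g-h\in C^{2,\alpha}_{2\delta}$ for some small $\delta>0$. Cut off $g-h$ far out in the collar. This gives a metric $\hat g$ on $Y$ that equals $g$ near infinity and is as close to $h$ in $C^{2,\alpha}_\delta$ as we wish. Let $\Psi$ and $\gamma$ be given by (B1).

Near infinity, $h+\gamma$ and $h$ are Einstein with the same constant. Because of the gauge condition, the linear part of the Einstein equation is $-\frac12(\Delta+2\mathcal{R})\gamma$. The remaining terms are at least quadratic in $\gamma$, $\nabla\gamma$ and $\nabla^2\gamma$. Hence
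\[
\gamma\in C^{2,\alpha}_{\delta'}\quad\text{implies}\quad(\Delta+2\mathcal{R})\gamma\in C^{0,\alpha}_{2\delta'}.
\]
We apply (B2), using surjectivity at the larger weight and injectivity at the smaller one. This gives $\gamma\in C^{2,\alpha}_{\delta''}$ for $\delta''=\min(2\delta',2m-1)$. After finitely many steps, $\gamma\in C^{2,\alpha}_{2m-1}$.

The function $r-t$ is bounded, and the volume form of $h$ is comparable to $e^{2mt}\,dt\wedge\theta\wedge(d\theta)^{m-1}$. Since $2(2m-1)>2m+1$ and $E=0$, condition \eqref{eq:asymptotic} holds for $\Phi=\Psi^{-1}$, restricted to a suitable domain $\mathcal{E}$. Theorem \ref{thm:main} gives an isometry $F$ with $\dist(F,\Phi)\to0$. It therefore induces the identity on $M$. \qed

\subsection{Proof of Corollary \ref{cor:sphere}}

Choose $m_0$ with $2m_0\ge N(20)$, and fix $m\ge m_0$. The metric $h_0$ has sectional curvature in $[-4,-1]$, and it satisfies $\norm{R}\le6$ and $\nabla R=0$. The metrics $h_J$ of (B3) are Einstein and converge to $h_0$ uniformly in $C^{2,\alpha}$. By elliptic regularity in harmonic coordinates, their curvature tensors converge uniformly together with all covariant derivatives. Hence $h_J$ is $20$-pinched for $J$ near $J_0$, and (i) follows from Theorem \ref{thm:ACHE}.

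For (ii), Gray's stability theorem identifies $\partial\Omega$ with the standard contact sphere carrying a compatible structure close to $J_0$. The Cheng--Yau metric of $\Omega$, suitably scaled, is ACHE with this conformal infinity \cite{CY,Mat18}. By (i), it is the only such filling. \qed

\end{document}
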